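\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Inf}{\mathcal I}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Product structure and the $C^1$ entropy formula]
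{Product structure and the Ledrappier--Young entropy formula
for $C^1$ diffeomorphisms without dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $m$ be an ergodic measure of a $C^1$ diffeomorphism. We prove that,
at most points and most small scales, the magnifications of $m$ are
asymptotically product measures, with one factor on each Oseledets
subspace. Neither domination nor hyperbolicity is assumed, and the result
is new for smooth diffeomorphisms as well. The same holds for conditional
measures. The dimensions of the factors, averaged over points and scales,
satisfy a Ledrappier--Young entropy formula.

Applications include dimension bounds for all $C^1$ diffeomorphisms, an
infinitesimal form of the Barreira--Pesin--Schmeling product theorem with
no subexponential error, and a formula and a Ruelle-type inequality for the
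Furstenberg entropy of random $C^1$ diffeomorphisms.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

\subsection{Introduction}

Entropy in a smooth system comes from expansion, and the share of the
expansion that becomes entropy depends on how the invariant measure fills
space. Ruelle's inequality \cite{Ruelle} gives the largest possible share,
and Pesin's formula \cite{Pesin} says that a smooth measure attains it.
Young \cite{Young} found the exact relation on surfaces. In arbitrary
dimension, Ledrappier and Young \cite{LY1,LY2} proved that an ergodic
measure of a $C^2$ diffeomorphism satisfies
\[
 h_m(f)=\sum_{\lambda_i>0}\lambda_i\gamma_i,
\]
where $\gamma_i$ lies between zero and the multiplicity of the exponent
$\lambda_i$. Brown \cite{Brown} lowered the regularity to $C^{1+\beta}$.

One usually thinks of $\gamma_i$ as the dimension of $m$ in the direction
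of the $i$-th Oseledets subspace, as though $m$ were locally a product over
these subspaces. The definition is less direct: $\gamma_i$ is the difference
between the dimensions of the conditional measures on two nested unstable
manifolds. The main support for the product picture is the theorem of
Barreira, Pesin, and Schmeling \cite{BPS}. For a hyperbolic measure of a
$C^{1+\beta}$ diffeomorphism, it compares the mass of a ball of radius $r$
with the product of its stable and unstable conditional masses, up to
factors $r^{\pm\eps}$. Errors of this size do not affect dimension, but they
leave the distribution of mass inside the ball undetermined.

These results rest on invariant manifolds, which a $C^1$ diffeomorphism may
lack \cite{Pugh,BCS}. A dominated splitting restores them \cite{ABC}, and
under this hypothesis the theory was carried over to class $C^1$ by Gan,
Tong, and Yang \cite{GTY} and by Tong \cite{Tong2,Tong3}. The last of these
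papers obtains the full formula when every positive Oseledets bundle is a
term of a dominated splitting. That hypothesis can fail even inside the
unstable bundle of an Anosov diffeomorphism.

We show that the product picture is correct, in an infinitesimal sense, for
every ergodic measure of every $C^1$ diffeomorphism. If the measure is
magnified around a typical point, then at most scales it is close to the
product of its projections to the Oseledets subspaces. This separates
all distinct exponents, including a zero exponent and exponents of the same
sign. The dimensions of the factors satisfy an exact entropy formula, and
they agree with the numbers of Ledrappier and Young in the classical
settings.

The price of this generality is an average over points and scales. We do
not assert that any measure is exact dimensional. Some averaging is
necessary, since ergodic measures with a zero exponent need not be exact
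dimensional \cite{LM}.

The proof uses no invariant manifolds and no holonomies. Its new ingredient
is an equality case of convexity. The entropy of a measure with respect to a
grid of boxes, averaged over scales, depends convexly on the logarithmic
side lengths. Invariance forces this function to be affine in the direction
of the Lyapunov exponents. Its second difference in that direction
dominates the mutual information between the Oseledets coordinates, which
must therefore vanish.

\subsection{Product structure}\label{subsec:product}

Let $M$ be a closed connected Riemannian manifold of dimension $d$,
rescaled so that its injectivity radius exceeds $d$. Let $f\in\Diff^1(M)$,
and let $m$ be an ergodic invariant probability measure. Denote \emph{all}
its distinct Lyapunov exponents by $\lambda_1>\dots>\lambda_k$, the
Oseledets splitting \cite{Oseledets} by $E^1\oplus\dots\oplus E^k$, and put
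$d_i=\dim E^i$. We follow \cite{Rokhlin} for measurable partitions,
conditional measures $m_x^\xi$, and conditional entropy. We write
$\xi\prec\xi'$ when $\xi'$ refines $\xi$, and use natural logarithms.

Call a measurable partition $\xi$ \emph{admissible} if
\[
 H_m(f^{-1}\xi\mid\xi)<\infty\quad\text{and}\quad H_m(f\xi\mid\xi)<\infty .
\]
The trivial partition is admissible, and its conditional measure is $m$.
Other examples are the past $\bigvee_{n\ge0}f^n\mathcal P$ of a finite
partition, the usual partitions subordinate to stable or unstable manifolds
when these exist, and the partition into fibers of any measurable factor.

Let $Q_x=\{v_1+\dots+v_k:v_i\in E^i(x),\ |v_i|\le1\}$. For $0<r\le1$, the
\emph{blow-up} of $m_x^\xi$ at $x$ and scale $r$ is the probability measure
\begin{equation}\label{eq:blowup}
 m^\xi_{x,r}(A)=\frac{m_x^\xi(\exp_x(rA))}{m_x^\xi(\exp_x(rQ_x))},
 \qquad A\subset Q_x .
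\end{equation}
Let $m^{\xi,i}_{x,r}$ be its marginal on $E^i(x)$. Write $W$ for the
Wasserstein distance of order one associated with the norm $\max_i|v_i|$.
It metrizes weak convergence on $Q_x$.

\begin{theorem}[Product structure]\label{thm:product}
For every admissible partition $\xi$, and in particular for $m$ itself,
\[
 \frac1{|J|}\int_J\int
 W\Bigl(m^\xi_{x,2^{-s}},\
 m^{\xi,1}_{x,2^{-s}}\otimes\dots\otimes m^{\xi,k}_{x,2^{-s}}\Bigr)
 \,dm(x)\,ds\longrightarrow0
\]
as $|J|\to\infty$, uniformly over intervals $J\subset[0,\infty)$.
\end{theorem}

At this level of generality one cannot expect the measure to be a product
on a neighborhood of fixed size. For example, a nonatomic measure of zero
entropy on a horseshoe has Dirac conditional measures on stable and
unstable manifolds.

\subsection{Entropy formulas}\label{subsec:formulas}

Choose intervals $J_l\subset[0,\infty)$ with $|J_l|\to\infty$ and a
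nonprincipal ultrafilter on the indices $l$. The associated \emph{scale
average} of a bounded measurable function $\psi$ is the limit along the
ultrafilter
\[
 \Av_s\psi(s)=\lim_l\frac1{|J_l|}\int_{J_l}\psi(s)\,ds .
\]
It is linear, positive, and translation invariant, and it vanishes on
functions that tend to zero. We call it a \emph{Ces\`aro average} if
$J_l=[0,T_l]$.

For $I\subset\{1,\dots,k\}$ and an integer $p\ge1$, we thin a ball by the
factor $2^{-p}$ in the directions indexed by $I$. This gives the slab
\[
 B^I(x,r,p)=\exp_x\Bigl\{v:|v|\le r,\
 \dist\Bigl(v,\bigoplus_{i\notin I}E^i(x)\Bigr)\le2^{-p}r\Bigr\}.
\]
The mean loss of mass is measured by
\begin{equation}\label{eq:slab}
 S^\xi(I,p)=\frac1{p\log2}\,\Av_s\int
 \log\frac{m_x^\xi(B(x,2^{-s}))}{m_x^\xi(B^I(x,2^{-s},p))}\,dm(x).
\end{equation}
The integral is bounded in $s$ by Lemma~\ref{lem:doubling}. This quantity
depends only on the measure and on the directions $E^i$.

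\begin{theorem}[Entropy formula]\label{thm:formula}
For every admissible partition $\xi$ and every scale average, there are
numbers $0\le\gamma_i(\xi)\le d_i$ such that
\begin{equation}\label{eq:additive}
 \lim_{p\to\infty}S^\xi(I,p)=\sum_{i\in I}\gamma_i(\xi)
 \qquad\text{for every }I\subset\{1,\dots,k\},
\end{equation}
and
\begin{equation}\label{eq:formula}
 H_m(f^{-1}\xi\mid\xi)-H_m(f\xi\mid\xi)=\sum_{i=1}^k\lambda_i\gamma_i(\xi).
\end{equation}
\end{theorem}

We call $\gamma_i(\xi)$ the \emph{partial dimensions}. They may depend on
the scale average, but their weighted sum does not. For a Ces\`aro average,
their plain sum is the information dimension along the chosen scales:
\begin{equation}\label{eq:total}
 \sum_i\gamma_i(\xi)
 =\lim_l\int\frac{\log m_x^\xi(B(x,r_l))}{\log r_l}\,dm(x),
 \qquad r_l=2^{-T_l}.
\end{equation}
The next theorem compares two partitions.

\begin{theorem}\label{thm:comparison}
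Fix a scale average, and let $\xi\prec\xi'$ be admissible. Then
$\gamma_i(\xi')\le\gamma_i(\xi)$ for every $i$. If equality holds for an
index $i$, the corresponding factors agree:
\[
 \Av_s\int W\bigl(m^{\xi,i}_{x,2^{-s}},m^{\xi',i}_{x,2^{-s}}\bigr)\,dm(x)=0 .
\]
\end{theorem}

Write $\gamma_i(m)$ for the partial dimensions of the trivial partition.
Let $E^u$, $E^s$, and $E^{cs}$ be the sums of the Oseledets bundles with
positive, negative, and nonpositive exponents. For the metric entropy we
obtain the following.

\begin{theorem}\label{thm:metric}
Let $\xi$ be the past of a finite generator of $(f,m)$. For every scale
average,
\begin{equation}\label{eq:metric}
 h_m(f)=\sum_{i=1}^k\lambda_i\gamma_i(\xi)
 \le\sum_{\lambda_i>0}\lambda_i\gamma_i(m)
 =\sum_{\lambda_i<0}|\lambda_i|\gamma_i(m).
\end{equation}
If $E^u\oplus E^{cs}$ is dominated on $\supp m$, and $\xi^u$ is an
increasing generating partition subordinate to the unstable manifolds, then
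\begin{equation}\label{eq:unstable}
 h_m(f)=\sum_{\lambda_i>0}\lambda_i\gamma_i(\xi^u).
\end{equation}
\end{theorem}

The first sum in \eqref{eq:metric} runs over all exponents, because
the atoms of $\xi$ need not be tangent to $E^u$. Formula \eqref{eq:unstable}
needs no domination inside $E^u$. It therefore applies to every $C^1$ Anosov
diffeomorphism. Proposition~\ref{prop:classical} identifies
$\gamma_i(\xi^u)$ with the transverse dimensions of \cite{LY2,Tong3} under
the hypotheses of those papers.

\subsection{Measure dimension}

The Lyapunov dimension of $m$ is
\[
 \dim_Lm=\max\Bigl\{\sum_it_i:0\le t_i\le d_i,\ \sum_i\lambda_it_i\ge0\Bigr\}.
\]

\begin{corollary}[Dimension bounds]\label{cor:dimension}
Let $\delta$ be a limit point of $\int\log m(B(x,r))\,dm(x)/\log r$ as
$r\to0$. Then $\delta\le\dim_Lm$. If $h_m(f)>0$, then also
\[
 \delta\ge h_m(f)\Bigl(\frac1{\lambda_1}+\frac1{|\lambda_k|}\Bigr).
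\]
\end{corollary}

At higher regularity, the upper bound goes back to Ledrappier
\cite{Ledrappier} and the lower bound to Young \cite{Young}. In class $C^1$,
see Wang and Cao \cite{WC} for dominated hyperbolic measures and Feng and
Simon \cite{FS} for repellers.

For a hyperbolic measure in the classical settings, the factors in
Theorem~\ref{thm:product} come from the stable and unstable conditional
measures. Let $\xi^u$ and $\xi^s$ be generating partitions subordinate to the
unstable and stable manifolds, increasing for $f$ and $f^{-1}$
respectively. Write $m_{x,r}$ for the blow-up of $m$, and $m^*_{x,r}$ for
the marginal of $m^{\xi^*}_{x,r}$ on $E^*(x)$, where $*\in\{u,s\}$.

\begin{corollary}[Hyperbolic measures]\label{cor:hyperbolic}
Suppose that $m$ has no zero exponent, and that either $f$ is $C^{1+\beta}$
or the Oseledets splitting is dominated on $\supp m$. Then
\[
 \lim_{T\to\infty}\frac1T\int_0^T\int
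 W\bigl(m_{x,2^{-t}},\ m^u_{x,2^{-t}}\otimes m^s_{x,2^{-t}}\bigr)
 \,dm(x)\,dt=0 .
\]
\end{corollary}

\subsection{Invariance principles}

Let $\rho$ be a Borel probability measure on $\Diff^1(M)$ for which
$\log\|Dg\|_\infty$ and $\log\|Dg^{-1}\|_\infty$ are integrable, and let
$\nu$ be an ergodic $\rho$-stationary measure. Its Furstenberg entropy is
\[
 h_F(\nu)=\int\KL(g_*\nu\,\|\,\nu)\,d\rho(g),
\]
where $\KL$ is relative entropy. It vanishes exactly when $\nu$ is
invariant under $\rho$-almost every $g$. The invariance principle of
Ledrappier \cite{LedrappierCocycles}, Crauel \cite{Crauel}, and Avila and
Viana \cite{AV} says that this happens if no exponent is negative.

We prove Theorems~\ref{thm:product}--\ref{thm:comparison} for cocycles, so
they apply to $\nu$. The Oseledets splitting then depends on the point and
on a two-sided sequence of maps, and the integrals are taken over both.

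\begin{corollary}[Furstenberg entropy]\label{cor:furstenberg}
The blow-ups of $\nu$ are asymptotically products along the Oseledets
splitting, in the sense of Theorem~\ref{thm:product}. For every scale
average, their partial dimensions satisfy
\[
 h_F(\nu)=-\sum_i\lambda_i\gamma_i(\nu)\le\sum_{\lambda_i<0}|\lambda_i|d_i .
\]
In particular, $\nu$ is invariant if and only if
$\sum_i\lambda_i\gamma_i(\nu)=0$.
\end{corollary}

Brown and Rodriguez Hertz \cite{BRH} proved a formula for $h_F$ in terms of
exact dimensions, and deduced the inequality above, for discrete driving
measures of finite entropy on $\Diff^{1+\beta}(M)$. They point out
\cite[Section~2.4]{BRH} that the inequality, suggested in \cite{AV}, is
expected in class $C^1$ but is missing from the literature. The corollary
also covers every self-affine measure, with no separation condition, since
invertible affine maps extend to projective space.

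For a partially hyperbolic diffeomorphism, the invariance principles of
\cite{CP,GTY,Tong3} give a product structure along center--unstable leaves
under hypotheses on the center foliation and its exponents. Each bundle of
a partially hyperbolic splitting is a sum of Oseledets bundles. Thus
Theorem~\ref{thm:product} gives an infinitesimal counterpart with no such
hypotheses. It does not give holonomy invariance at a fixed scale.

\subsection{Related work}

Ben Ovadia \cite{BO} proved an asymptotic product structure inside unstable
leaves of $C^{1+\beta}$ diffeomorphisms, with subexponential errors as in
\cite{BPS}. Ben Ovadia and Rodriguez-Hertz \cite{BORH} extended the lower
dimension bound of \cite{BPS} to nonhyperbolic measures, and Brown and Lee
\cite{BL} treated hyperbolic stationary measures. Gibbs measures of Anosov
systems have a local product structure at a fixed scale; see
\cite{Climenhaga}.

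The statistical study of blow-ups was developed by Furstenberg
\cite{Furstenberg} and Hochman \cite{Hochman}. Product or fibered blow-ups
were found by Ferguson, Fraser, and Sahlsten \cite{FFS} for Bernoulli
measures on self-affine carpets, and by Kempton \cite{Kempton} for a class
of planar self-affine measures. The layer inequality of
Section~\ref{sec:lower} is a form of the local entropy averages of Hochman
and Shmerkin \cite{HS}. Submodularity for grids of anisotropic boxes also
underlies the multislicing method of B\'enard and He \cite{BH}. Those works
use such inequalities to obtain lower bounds on dimension. Here we show that
invariance forces equality.

\subsection{Outline of the proof}

Section~\ref{sec:geometry} sets up cocycles and elementary estimates. In
Section~\ref{sec:partitions} we fix a large time $N$ and condition on a
finite partition, on whose atoms the Oseledets frame is nearly constant and
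$f^{\pm N}$ is nearly linear. Pulling back a fine cubical grid by
$f^{\pm N}$ gives a grid of boxes, with logarithmic sides shifted by about
$\pm N(\lambda_1,\dots,\lambda_k)$. By invariance, its entropy differs from
that of the cubical grid by about $\pm Nh$, where $h$ is the left side of
\eqref{eq:formula}. The scale tends to zero while $N$ stays fixed, so no
modulus of continuity of $Df$ is needed.

In Section~\ref{sec:lower} we bound the entropy of a grid of boxes from
below by cutting it into layers of fixed thickness. In
Section~\ref{sec:upper} we add the bounds for $N$ and $-N$. The terms
$\pm Nh$ cancel. What remains shows that, inside a typical small cube, the
next digits of the Oseledets coordinates are almost independent. We then
pass from cubes to slabs and blow-ups. Section~\ref{sec:consequences}
completes the proofs.

\section{Geometric preliminaries}\label{sec:geometry}

The letter $C$ denotes a constant that depends only on $M$, on the charts
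fixed below, and on the Lyapunov exponents. Its value may change from line
to line. Balls are closed. Statements about pairs of points in an atom are
understood after removing a null set. We write $\nu_A$ for the normalized
restriction of a measure $\nu$ to a set $A$.

\subsection{Cocycles, frames, and charts}

\begin{definition}
A \emph{$C^1$ cocycle} consists of an ergodic automorphism $T$ of a
Lebesgue probability space $(\Omega,m)$ and measurable maps
$\pi:\Omega\to M$ and $\omega\mapsto f_\omega\in\Diff^1(M)$, such that
$\pi(T\omega)=f_\omega(\pi\omega)$ and
\[
 \ell(\omega)=\log\max\{\|Df_\omega\|_\infty,\|Df_\omega^{-1}\|_\infty\}
\]
is integrable.
\end{definition}

A single diffeomorphism is the case $\Omega=M$, $\pi=\mathrm{id}$,
$T=f_\omega=f$. For $t\ge0$ put
$f^t_\omega=f_{T^{t-1}\omega}\circ\dots\circ f_\omega$ and
$f^{-t}_\omega=(f^t_{T^{-t}\omega})^{-1}$, so that
$\pi(T^t\omega)=f^t_\omega(\pi\omega)$ for all $t\in\Z$. We always write
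$x=\pi\omega$. Oseledets' theorem gives an invariant splitting
$T_xM=\bigoplus_iE^i(\omega)$ with
\[
 \lim_{t\to\pm\infty}\frac1t\log|D_xf^t_\omega v|=\lambda_i,
\]
uniformly over unit vectors $v\in E^i(\omega)$.

Write $\R^d=\R^{d_1}\times\dots\times\R^{d_k}$, with the norm
$\|y\|=\max_i|y_i|$. For $b\in\Z^k$ put $2^by=(2^{b_i}y_i)_i$. Let
$[y]\in\Z^d$ be the coordinatewise integer part. Choose measurably linear
isomorphisms $P_\omega:T_xM\to\R^d$ that map each $E^i(\omega)$
isometrically onto the $i$-th factor. Then $|v|\le k\|P_\omega v\|$.

Fix a finite Borel partition $\U$ of $M$ into small sets. For each $U\in\U$
fix a smooth bi-Lipschitz chart $\varphi_U$ on a neighborhood of
$\overline U$, in such a way that the images are bounded and pairwise
disjoint. The map $\varphi:M\to\R^d$ equal to $\varphi_U$ on $U$ is a Borel
injection. We write $D_x\varphi=D_x\varphi_U$ for $x\in U$, and set
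\[
 X_t=\varphi\circ\pi\circ T^t,\qquad
 L_\omega=P_\omega\circ(D_x\varphi)^{-1}\in GL_d(\R).
\]

\subsection{Admissible partitions}

For a measurable partition $\xi$ of $\Omega$, put
\[
 \mu^\xi_\omega=\pi_*m^\xi_\omega,\qquad
 \xi_t=T^{-t}\xi,\qquad \xi_{[N]}=\bigvee_{|t|\le N}\xi_t .
\]
For $\xi\prec\zeta$, the conditional mutual information is
\[
 \Inf(X_t;\zeta\mid\xi)
 =\int\KL\bigl((X_t)_*m^\zeta_\omega\,\big\|\,(X_t)_*m^\xi_\omega\bigr)\,dm(\omega).
\]
Relative entropy is the increasing limit of its values on a refining and
generating sequence of finite partitions \cite{Gray}. Hence
\begin{equation}\label{eq:information}
 \Inf(X_t;\zeta\mid\xi)
 =\lim_{n\to\infty}\bigl(H_m([2^nX_t]\mid\xi)-H_m([2^nX_t]\mid\zeta)\bigr).
\end{equation}
It follows that $\Inf$ is additive along chains $\xi\prec\eta\prec\zeta$ and
that $\Inf(X_t;\zeta\mid\xi)\le H_m(\zeta\mid\xi)$. By the definition,
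equality holds here when $\pi$ is injective. If
$\Inf(X_0;\zeta\mid\xi)<\infty$, then $\mu^\zeta_\omega\ll\mu^\xi_\omega$
almost everywhere.

\begin{definition}
A measurable partition $\xi$ of $\Omega$ is \emph{admissible} if
$\omega\mapsto f_\omega$ is $\xi$-measurable and
$\Inf(X_0;\xi_{[N]}\mid\xi)<\infty$ for every $N$. We then put
\[
 h(\xi)=\Inf(X_0;\xi\vee\xi_1\mid\xi)-\Inf(X_0;\xi\vee\xi_{-1}\mid\xi).
\]
\end{definition}

For a single diffeomorphism this agrees with
Section~\ref{subsec:product}, because
$H_m(\xi_{[N]}\mid\xi)\le NH_m(\xi_1\mid\xi)+NH_m(\xi_{-1}\mid\xi)$. In that
case $h(\xi)$ is the left side of \eqref{eq:formula}. For a cocycle, we
define blow-ups $m^\xi_{\omega,r}$, slabs, and $S^\xi(I,p)$ by
\eqref{eq:blowup} and \eqref{eq:slab}, using $\mu^\xi_\omega$ and
$E^i(\omega)$ in place of $m^\xi_x$ and $E^i(x)$. Our goal is the following
statement.

\begin{theorem}\label{thm:cocycle}
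Theorems~\ref{thm:product}--\ref{thm:comparison} and \eqref{eq:total} hold
for every $C^1$ cocycle, with $h(\xi)$ on the left side of
\eqref{eq:formula}.
\end{theorem}

\subsection{Doubling and differentiation}

\begin{lemma}\label{lem:doubling}
Let $\nu$ be a probability measure on $M$ or on $\R^d$. For $r>0$ and
$R\ge1$,
\[
 \int\frac{\nu(B(z,Rr))}{\nu(B(z,r))}\,d\nu(z)\le CR^d .
\]
\end{lemma}
\begin{proof}
By Fubini's theorem, the integral equals
$\int\int_{B(y,Rr)}\nu(B(z,r))^{-1}\,d\nu(z)\,d\nu(y)$. Divide $B(y,Rr)$
into at most $CR^d$ Borel sets of diameter at most $r$. Each contributes at
most $1$ to the inner integral.
\end{proof}

Since $B(x,2^{-p}r)\subset B^I(x,r,p)\subset B(x,r)$, the integrand in
\eqref{eq:slab} is nonnegative and has integral at most $Cp$. For fixed $p$
it is uniformly integrable as $s$ varies.

\begin{lemma}\label{lem:grids}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
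\item Let $\nu$ be a compactly supported probability measure on $\R^d$. Its
entropy with respect to any translate of the unit grid differs from
$-\int\log\nu(B(y,1))\,d\nu(y)$ by at most $C$.
\item Let $Y,Y':\Omega\to\R^d$ be bounded and measurable, let $\zeta$ be a
measurable partition, and let $K\ge0$ be $\zeta$-measurable. Suppose that
\[
 \|Y'(\omega')-Y'(\omega)\|\le e^{K(\omega)}\|Y(\omega')-Y(\omega)\|
 \quad\text{whenever }\omega'\in\zeta(\omega).
\]
Then $H_m([Y']\mid\zeta)\le H_m([Y]\mid\zeta)+d\int K\,dm+C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $D(y)$ be the grid cube containing $y$. Since
$D(y)\subset B(y,\sqrt d)$, Lemma~\ref{lem:doubling} bounds
$\int\nu(D(y))/\nu(B(y,1))\,d\nu$. The ball $B(y,1)$ is covered by $D(y)$
and the adjacent cubes, so $\int\nu(B(y,1))/\nu(D(y))\,d\nu\le3^d$. Apply
Jensen's inequality to both bounds.

(b) Once the atom of $\zeta$ and the value of $[Y]$ are fixed, $[Y']$ takes
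at most $Ce^{dK}$ values.
\end{proof}

The next lemma says that a finite amount of additional information is
invisible at small scales.

\begin{lemma}\label{lem:differentiation}
Let $\xi\prec\zeta$ and $\Inf(X_0;\zeta\mid\xi)<\infty$. Let $A_{\omega,r}$
be a measurable family of sets with
$B(x,r/R(\omega))\subset A_{\omega,r}\subset B(x,R(\omega)r)$, where $R\ge1$
is measurable and finite. The following hold in measure as $r\to0$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item The ratio $\mu^\zeta_\omega(A_{\omega,r})/\mu^\xi_\omega(A_{\omega,r})$
converges to a positive finite limit that does not depend on the family.
\item The total variation distance between the normalized restrictions of
$\mu^\zeta_\omega$ and $\mu^\xi_\omega$ to $A_{\omega,r}$ tends to zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mu^\zeta_\omega=\phi_\omega\mu^\xi_\omega$, where $\phi_\omega$
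depends only on $\zeta(\omega)$. On this atom the point $x$ has law
$\mu^\zeta_\omega$. By the Lebesgue--Besicovitch theorem
\cite[Sections~2.8--2.9]{Federer}, for almost every $\omega$ we have
$0<\phi_\omega(x)<\infty$, and the $\mu^\xi_\omega$-mean of
$|\phi_\omega-\phi_\omega(x)|$ over $B(x,r)$ tends to zero.

On $\{R\le R_0\}$, the mean over $A_{\omega,r}$ is at most the mean over
$B(x,R_0r)$ multiplied by
$\mu^\xi_\omega(B(x,R_0r))/\mu^\xi_\omega(B(x,r/R_0))$. This factor is
bounded in $L^1$, uniformly in $r$, by Lemma~\ref{lem:doubling}. As $R_0$ is
arbitrary, the mean over $A_{\omega,r}$ tends to zero in measure. Both
assertions follow, with the limit $\phi_\omega(x)$ in (a).
\end{proof}

\section{Partitions and linear coordinates}\label{sec:partitions}

Fix a cocycle, an admissible partition $\xi$, and a scale average. Put
$h=h(\xi)$.

\subsection{Entropy along the orbit}

\begin{lemma}\label{lem:orbit}
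Let $\beta$ be a finite partition and $\zeta=\xi_{[N]}\vee\beta$. Then
$\Inf(X_0;\zeta\mid\xi)<\infty$, and for $|t|\le N$,
\[
 \lim_{n\to\infty}\bigl(H_m([2^nX_t]\mid\zeta)-H_m([2^nX_0]\mid\zeta)\bigr)=th .
\]
\end{lemma}
\begin{proof}
Put $\Inf_t=\Inf(X_t;\zeta\mid\xi_t)$. By additivity and invariance,
\[
 \Inf_t\le\Inf(X_0;\xi_{[2N]}\mid\xi)+H_m(\beta)<\infty .
\]
The entropy $H_m([2^nX_t]\mid\xi_t)$ does not depend on $t$. Thus
\eqref{eq:information} shows that the limit exists and equals
$\Inf_0-\Inf_t$. For $-N\le t<N$ and $\eta=\xi_t\vee\xi_{t+1}$, we have
\begin{align*}
 \Inf_t&=\Inf(X_t;\eta\mid\xi_t)+\Inf(X_t;\zeta\mid\eta),\\
 \Inf_{t+1}&=\Inf(X_{t+1};\eta\mid\xi_{t+1})+\Inf(X_{t+1};\zeta\mid\eta).
\end{align*}
On each atom of $\eta$, the variable $X_{t+1}$ is the image of $X_t$ under a
fixed Borel injection. The last terms of the two lines are therefore equal.
By invariance, the first terms differ by $h$. Hence $\Inf_t-\Inf_{t+1}=h$.
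\end{proof}

\subsection{Adapted partitions}

\begin{proposition}[Linear coordinates]\label{prop:model}
For every $0<\eps<1/4$ there are an integer $N\ge1/\eps$, a vector
$a\in\Z^k$, a finite partition $\beta\succ\pi^{-1}\U$, a union $G$ of atoms
of $\beta$, and a $\beta$-measurable map $L:\Omega\to GL_d(\R)$ with the
following properties. None of these objects depends on $\xi$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item Every positive integer $p\le1/\eps$ divides every $a_i$. The numbers
$\alpha_i=a_i\log2/N$ satisfy $|\alpha_i-\lambda_i|\le\eps$ and
$\alpha_j-\alpha_{j+1}\ge(\lambda_j-\lambda_{j+1})/2$.
\item We have $m(G)\ge1-\eps$, and
$\|L(\omega)L_\omega^{-1}-\mathrm{id}\|\le\eps$ on $G$.
\item Put $Y=LX_0$ and $\zeta=\xi_{[N]}\vee\beta$. There is a
$\zeta$-measurable function $K\ge0$ with $\int K\,dm\le C\eps N$ such that,
for $\sigma\in\{-1,0,1\}$ and $\omega'\in\zeta(\omega)$, the two numbers
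\[
 \|X_{\sigma N}(\omega')-X_{\sigma N}(\omega)\|,\qquad
 \|2^{\sigma a}(Y(\omega')-Y(\omega))\|
\]
are within a factor $e^{K(\omega)}$ of each other.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $0<\eps'\le\eps$ such that $\int_E\ell\,dm\le\eps$ whenever
$m(E)\le\eps'$. Let $a_i$ be a multiple of $\lfloor1/\eps\rfloor!$ nearest
to $N\lambda_i/\log2$. Then (1) holds for all large $N$.

Let $A^t_\omega=D_{\pi T^t\omega}\varphi\circ D_xf^t_\omega\circ(D_x\varphi)^{-1}$.
The matrix $L_{T^t\omega}A^t_\omega L_\omega^{-1}$ is block diagonal, and
the singular values of its $i$-th block are $e^{t\lambda_i+o(t)}$ almost
everywhere. The law of $L_{T^t\omega}$ does not depend on $t$. We may thus
fix $N$ so large that
\begin{equation}\label{eq:oseledets}
 \bigl\|(A^{\sigma N}_\omega L_\omega^{-1}2^{-\sigma a})^{\pm1}\bigr\|
 \le e^{\eps N},\qquad\sigma\in\{-1,0,1\},
\end{equation}
outside a set of measure $\eps'/2$.

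The maps $f^{\sigma N}_\omega$ are differentiable at $x$, with invertible
derivatives. Hence there is $r(\omega)>0$ such that
\begin{equation}\label{eq:linear}
 \bigl\|\varphi(f^{\sigma N}_\omega z)-\varphi(f^{\sigma N}_\omega x)
 -A^{\sigma N}_\omega w\bigr\|\le\tfrac12\|A^{\sigma N}_\omega w\|,
 \qquad w=\varphi(z)-\varphi(x),
\end{equation}
whenever $z\in\U(x)\cap B(x,r(\omega))$ and
$f^{\sigma N}_\omega z\in\U(f^{\sigma N}_\omega x)$.

Choose $G$ with $m(G)\ge1-\eps'$ on which \eqref{eq:oseledets} holds,
$r(\omega)\ge r_0>0$, and $L_\omega^{\pm1}$ is bounded. Divide $G$ into
finitely many sets whose images under $\pi$ have diameter at most $r_0$. We
do this so finely that, on each set, $L_\omega$ is close enough to a constant
matrix $L$ to give
\begin{equation}\label{eq:frame}
 \|2^{\sigma a}LL_\omega^{-1}2^{-\sigma a}-\mathrm{id}\|\le\eps,
 \qquad\sigma\in\{-1,0,1\}.
\end{equation}
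Put $L=\mathrm{id}$ on $\Omega\setminus G$. Let $\beta$ be the join of this
finite partition with the three partitions $(\pi T^{\sigma N})^{-1}\U$. Then
(2) holds.

If $\omega'\in\zeta(\omega)$, then $f^{\sigma N}_{\omega'}=f^{\sigma N}_\omega$.
On $G$, estimates \eqref{eq:oseledets}--\eqref{eq:frame} with $z=\pi\omega'$
give (3) with $K=\eps N+\log4$. Outside $G$ we use the Lipschitz constants
of the charts, of $2^{\pm a}$, and of the maps $f_{T^t\omega}^{\pm1}$. They
give (3) with $K=CN+\sum_{|t|\le N}\ell\circ T^t$, which is
$\zeta$-measurable. The choice of $\eps'$ yields $\int K\,dm\le C\eps N$.
\end{proof}

For each $\eps$ we fix such data, and call them the \emph{$\eps$-model}. We
keep the notation $Y$ and $\zeta$.

We also need to compare $Y$ with the Oseledets coordinates. For
$\omega\in G$ and $U=\U(x)$, put
$\Psi_\omega(z)=L(\omega)(\varphi_U(z)-\varphi_U(x))$. The measure
$\mu^\zeta_\omega$ is carried by $U$, and its image under $\Psi_\omega$ is
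the law of $Y-Y(\omega)$ on the atom $\zeta(\omega)$. The derivative of
$\Psi_\omega\circ\exp_x$ at the origin is $L(\omega)L_\omega^{-1}P_\omega$.
Since $L$ takes finitely many values and the charts are smooth, (2) gives
\begin{equation}\label{eq:coordinates}
 \|\Psi_\omega(\exp_xv)-P_\omega v\|\le2\eps\|P_\omega v\|
\end{equation}
for all sufficiently small $v$, uniformly in $\omega\in G$. As the charts
are bi-Lipschitz, every $z\in U$ with $\Psi_\omega(z)$ sufficiently small
equals $\exp_xv$ for such a vector $v$.

\section{Lower bound for the entropy of boxes}\label{sec:lower}

Fix an $\eps$-model. For $b\in\Z^k$, consider a randomly translated grid of
boxes with side $2^{-b_i}$ in the $i$-th factor. Its conditional entropy is
\[
 \Phi(b)=\int_{[0,1)^d}H_m\bigl([2^b(Y+u)]\bigm|\zeta\bigr)\,du .
\]
Write $\one_I\in\Z^k$ for the indicator vector of $I$, and put
$e_i=\one_{\{i\}}$ and $\one=(1,\dots,1)$. Dyadic grids are nested, so
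$0\le\Phi(b+e_i)-\Phi(b)\le d_i\log2$. We can therefore define
\[
 F(b)=\Av_n\bigl(\Phi(n\one+b)-\Phi(n\one)\bigr),
\]
where a sequence is averaged by putting $n=\lfloor s\rfloor$.

The values of $F$ at $\pm a$ are determined by the dynamics.
Proposition~\ref{prop:model}(3) and Lemma~\ref{lem:grids}(b) give
\[
 \bigl|\Phi(n\one+\sigma a)-H_m([2^nX_{\sigma N}]\mid\zeta)\bigr|\le C\eps N
\]
for all $n$ and $\sigma\in\{-1,0,1\}$. By Lemma~\ref{lem:orbit},
\begin{equation}\label{eq:dynamic}
 |F(a)-Nh|\le C\eps N,\qquad |F(-a)+Nh|\le C\eps N .
\end{equation}
The following lower bound does not involve the dynamics.

\begin{lemma}[Layer inequality]\label{lem:layers}
Let $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum. For
$b,b'\in\Z^k$,
\begin{equation}\label{eq:submodular}
 F(b+\one)=F(b)+F(\one),\qquad
 F(b)+F(b')\ge F(b\vee b')+F(b\wedge b').
\end{equation}
If all $b_i$ are nonnegative multiples of $p$, then
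\begin{equation}\label{eq:layers}
 F(b)\ge\sum_{l\ge1}F\bigl(p\one_{\{i\,:\,b_i\ge lp\}}\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The identity in \eqref{eq:submodular} follows from translation invariance of
the average. For fixed $u$, the grids indexed by $b$ and $b'$ both refine the
grid indexed by $b\wedge b'$, and their join is the grid indexed by
$b\vee b'$. Subadditivity of entropy, conditionally on $\zeta$ and on the
coarse grid, gives the inequality for $\Phi$. Averaging gives it for $F$.

Now take $b'=p\one$. Since $b\vee p\one=(b-p\one)^++p\one$, we obtain
\[
 F(b)\ge F((b-p\one)^+)+F(b\wedge p\one).
\]
Here $b\wedge p\one=p\one_{\{i:b_i\ge p\}}$. Induction on $\max_ib_i$,
starting from $F(0)=0$, proves \eqref{eq:layers}.
\end{proof}

\section{Upper bound for mutual information}\label{sec:upper}

\subsection{Independence inside a cell}

Put $g_i=g_i(\eps)=F(e_i)/\log2\in[0,d_i]$.

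\begin{proposition}\label{prop:key}
For every integer $1\le p\le1/\eps$ and every $I\subset\{1,\dots,k\}$,
\[
 \Bigl|\frac{F(p\one_I)}{p\log2}-\sum_{i\in I}g_i\Bigr|\le C\eps,
 \qquad\text{and}\qquad
 \Bigl|h-\sum_i\lambda_ig_i\Bigr|\le C\eps .
\]
\end{proposition}
\begin{proof}
Put $g(I)=F(p\one_I)/(p\log2)$ and $\bar g=F(\one)/\log2$. By
\eqref{eq:submodular}, the set function $g$ is submodular, hence
subadditive, and its value on $\{1,\dots,k\}$ is $\bar g$. For $1\le j<k$
set
\[
 w_j=\alpha_j-\alpha_{j+1},\qquad
 c_j=g(\{1,\dots,j\})+g(\{j+1,\dots,k\})-\bar g\ge0,
\]
and put
\[
 V=\alpha_k\bar g+\sum_jw_j\,g(\{1,\dots,j\}).
\]
Apply \eqref{eq:layers} to the vectors $a-a_k\one$ and $a_1\one-a$. In the
first, the layer $\{1,\dots,j\}$ occurs $(a_j-a_{j+1})/p$ times. In the
second, the complementary layer occurs equally often. This gives
\begin{align*}
 F(a)/N&\ge V,\\
 F(-a)/N&\ge-\alpha_1\bar g+\sum_jw_j\,g(\{j+1,\dots,k\})
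 =-V+\sum_jw_jc_j .
\end{align*}
Combining these bounds with \eqref{eq:dynamic}, we find
\[
 h-C\eps+\sum_jw_jc_j\le V\le h+C\eps .
\]
Since $w_j\ge(\lambda_j-\lambda_{j+1})/2>0$, it follows that
\begin{equation}\label{eq:defect}
 \sum_jc_j\le C\eps,\qquad|V-h|\le C\eps .
\end{equation}

Submodularity for the sets $\{1,\dots,j\}$ and $\{j,\dots,k\}$ gives
\[
 g(\{j\})+g(\{j+1,\dots,k\})-g(\{j,\dots,k\})\le c_j .
\]
Summing over $j$, we get $\sum_ig(\{i\})-\bar g\le C\eps$. Since
$\bar g\le g(I)+\sum_{i\notin I}g(\{i\})$, we conclude that
\[
 0\le\sum_{i\in I}g(\{i\})-g(I)\le C\eps\qquad\text{for every }I.
\]
By \eqref{eq:layers} we have $g(\{i\})\ge g_i$. On the other hand,
$\sum_ig(\{i\})\le\bar g+C\eps\le\sum_ig_i+C\eps$. Thus
$|g(\{i\})-g_i|\le C\eps$, and the first assertion follows. Substituting it
into the definition of $V$ gives $|V-\sum_i\alpha_ig_i|\le C\eps$. The second
assertion now follows from \eqref{eq:defect}.
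\end{proof}

\subsection{From cells to slabs}

\begin{proposition}\label{prop:slabs}
Let $p,c\ge1$ be integers and $\eps\le2^{-p}$. For every $I$,
\[
 \Bigl|S^\xi(I,p)-\frac{F(p\one_I)}{p\log2}\Bigr|
 \le C\Bigl(\eps+m\{\|P_\omega\|>2^c\}+\frac cp\Bigr).
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:differentiation}(a) and uniform integrability, we may
replace $\mu^\xi_\omega$ by $\mu^\zeta_\omega$ in the definition of
$S^\xi(I,p)$.

Let $G_c$ be the union of the atoms of $\beta$ that lie in $G$ and meet
$\{\|P_\omega\|\le2^c\}$. Its complement has measure at most
$\eps+m\{\|P_\omega\|>2^c\}$. By Proposition~\ref{prop:model}(2), we have
$\|P_\omega\|\le C2^c$ on $G_c$. For $\omega\in G_c$, it follows that
\[
 C^{-1}2^{-c}\max_{i\in I}|(P_\omega v)_i|
 \le\dist\Bigl(v,\bigoplus_{i\notin I}E^i(\omega)\Bigr)
 \le k\max_{i\in I}|(P_\omega v)_i| .
\]
Put $R_\omega(b)=\{z\in\U(x):\|2^b\Psi_\omega(z)\|\le1\}$. We combine the
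last inequalities, for $I$ and for the full index set, with
\eqref{eq:coordinates} and $\eps\le2^{-p}$. They give an integer $c'\le Cc$
such that
\[
 R_\omega((n+c')\one+p\one_I)\subset B^I(x,2^{-s},p)\cap\U(x)
 \subset R_\omega((n-c')\one+p\one_I)
\]
for all large $s$, where $n=\lfloor s\rfloor$. The same holds for the empty
index set, for which the slab is the ball $B(x,2^{-s})$.

Consider an atom of $\zeta$ in $G_c$. By Lemma~\ref{lem:grids}(a), the mean of
$-\log\mu^\zeta_\omega(R_\omega(b))$ over this atom is within $C$ of the
entropy of $[2^b(Y+u)]$ on it. Adding $\pm c'\one$ to $b$ changes that
entropy by at most $dc'\log2$. So the mean over the atom of the integrand in
\eqref{eq:slab} is within $Cc$ of the conditional entropy of
$[2^{n\one+p\one_I}(Y+u)]$ given $[2^{n}(Y+u)]$ on the atom. On each
remaining atom, both quantities lie in $[0,Cp]$. Integrate over atoms and
over $u$, average over $s$, and divide by $p\log2$.
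\end{proof}

\subsection{From cells to blow-ups}

For a compactly supported probability measure $\nu$ on $\R^d$, let
$\Delta(\nu)$ be its distance to the product of its $k$ marginals. Coupling
factor by factor shows that
\begin{equation}\label{eq:lipschitz}
 |\Delta(\nu)-\Delta(\nu')|\le(k+1)W(\nu,\nu').
\end{equation}
We regard blow-ups as measures on the unit ball of $\R^d$ by means of
$P_\omega$.

\begin{proposition}\label{prop:blowups}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item We have $\Av_s\int\Delta(m^\xi_{\omega,2^{-s}})\,dm=0$.
\item Let $\xi'\succ\xi$ be admissible, and let $g_i'(\eps)$ be the
corresponding numbers. If $g_i(\eps)-g_i'(\eps)\to0$ as $\eps\to0$, then
$\Av_s\int W(m^{\xi,i}_{\omega,2^{-s}},m^{\xi',i}_{\omega,2^{-s}})\,dm=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $0<\theta<1/2$. Choose an integer $q$ with $2^{1-q}\sqrt d\le\theta^2$,
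and put $p=2q$. We use an $\eps$-model with $\eps\le\min\{\theta^2/2,1/p\}$,
and we shall take $\eps$ smaller in terms of $\theta$. By
Lemma~\ref{lem:differentiation}(b) and \eqref{eq:lipschitz}, the averages in
the statement do not change when $\xi$ and $\xi'$ are replaced by $\zeta$ and
$\zeta'=\xi'_{[N]}\vee\beta$.

(a) For large $s$, put $r=2^{-s}$ and $n=\lfloor s\rfloor-q$. Let $\Ex$
denote expectation over $(\omega,u)\in\Omega\times[0,1)^d$. Put
$y=Y(\omega)+u$, and let $\nu$ be the law of $Y+u$ on the atom
$\zeta(\omega)$. Let $D$ be the dyadic cube of side $2^{-n}$ containing $y$,
and let $\kappa=\bigotimes_i\nu_D^i$ be the product of the marginals of
$\nu_D$. We call the dyadic cubes of side $2^{-n-p}$ \emph{small}. Their
diameter is at most $\theta^2r$. Put
\[
 \tau=\sum_{Z\text{ small}}|\nu_D(Z)-\kappa(Z)| .
\]
The relative entropy of $\nu_D$ with respect to $\kappa$ on small cubes is
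the sum of the marginal entropies minus the joint entropy. Pinsker's
inequality and Proposition~\ref{prop:key} therefore give
\begin{equation}\label{eq:pinsker}
 \Av_s\Ex\tau^2\le2\Bigl(\sum_iF(pe_i)-F(p\one)\Bigr)\le C\eps p .
\end{equation}

Consider the following conditions.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item $\omega\in G$ and $B(y,2r)\subset D$.
\item $\nu(B(y,(1-\theta^2)r))\ge(1-\theta)\,\nu(B(y,(1+\theta^2)r))$.
\item $\nu(B(y,r))\ge\theta2^{-qd}\,\nu(D)$.
\item $\tau\le\theta^22^{-qd}$.
\end{enumerate}
We claim that each fails with probability at most $C\theta$, on average over
$s$. For (i), note that $y$ is uniformly distributed modulo $2^{-n}\Z^d$ and
that $2^nr\le2^{-q}$. For (iii), use $D\subset B(y,2^{q+1}\sqrt d\,r)$,
Lemma~\ref{lem:doubling}, and Markov's inequality. For (iv), use
\eqref{eq:pinsker} and take $\eps$ small.

For (ii), consider $\psi(s)=-\Ex\log\nu(B(y,2^{-s}))$. This function is
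nondecreasing, and $\psi(s+1)-\psi(s)\le C$ by Lemma~\ref{lem:doubling}. The
function $t\mapsto\Av_s(\psi(s+t)-\psi(s))$ is additive and monotone, so it
is linear, with slope at most $C$. The logarithm of the ratio of the two
masses in (ii) thus has average at most $C\theta^2$. It exceeds $\theta$
when (ii) fails, and Markov's inequality proves the claim.

Assume (i)--(iv). Let $A$ be the union of the small cubes that meet
$B(y,r)$. This is a product set $A_1\times\dots\times A_k$, and
\[
 B(y,r)\subset A\subset B(y,(1+\theta^2)r)\subset D .
\]
By (iii) and (iv), we have $\kappa(A)>0$ and
\[
 \sum_{Z\text{ small}}|\nu_A(Z)-\kappa_A(Z)|
 \le\frac{2\tau}{\nu_D(A)}\le2\theta .
\]
Let $\Lambda(z)=(z-y)/r$. Then $W(\Lambda_*\nu_A,\Lambda_*\kappa_A)\le C\theta$.

Next we compare $\Lambda_*\nu_A$ with the blow-up. By
\eqref{eq:coordinates}, the map $y+\Psi_\omega$ sends the restriction of
$\mu^\zeta_\omega$ to the Oseledets box of size $r$ to the restriction of
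$\nu$ to a set lying between $B(y,(1-\theta^2)r)$ and $B(y,(1+\theta^2)r)$.
By (ii), the normalization of the latter restriction is within $C\theta$ of
$\nu_A$ in total variation. Also,
$\|r^{-1}\Psi_\omega(\exp_x(rv))-P_\omega v\|\le2\eps$ whenever
$\|P_\omega v\|\le1$. Altogether,
\begin{equation}\label{eq:approximation}
 W\bigl(m^\zeta_{\omega,r},\Lambda_*\kappa_A\bigr)\le C\theta .
\end{equation}
The measure $\kappa_A=\bigotimes_i(\nu_D^i)_{A_i}$ is a product. Hence
\eqref{eq:lipschitz} gives $\Delta(m^\zeta_{\omega,r})\le C\theta$. Since
$\Delta\le2$ for every blow-up, the average in (a) is at most $C\theta$. As
$\theta$ is arbitrary, it is zero.

(b) Carry out the same construction for $\zeta'$, marking the resulting
objects with a prime. The point $y$ and the sets $D$ and $A$ are unchanged.
Let $\tau_i$ be the $\ell^1$ distance between $\nu_D^i$ and $(\nu'_D)^i$ on
the dyadic cubes of side $2^{-n-p}$ in $\R^{d_i}$. Since $\zeta\prec\zeta'$,
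Pinsker's inequality and Proposition~\ref{prop:key} give
\[
 \Av_s\Ex\tau_i^2\le2\bigl(F(pe_i)-F'(pe_i)\bigr)
 \le Cp\bigl(|g_i(\eps)-g_i'(\eps)|+\eps\bigr).
\]
Take $\eps$ small. Outside an event of average probability $C\theta$,
conditions (i)--(iv) then hold for both partitions, and
$\tau_i\le\theta^22^{-qd}$. We also have
$\nu_D^i(A_i)\ge\nu_D(A)\ge\theta2^{-qd}$. As in (a), the $i$-th marginals of
$\Lambda_*\kappa_A$ and $\Lambda_*\kappa'_A$ are then within distance
$C\theta$. Estimate \eqref{eq:approximation}, for $\zeta$ and for $\zeta'$,
bounds the average in (b) by $C\theta$.
\end{proof}

\section{Entropy formulas}\label{sec:consequences}

\subsection{The product structure and the general formula}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
Proposition~\ref{prop:blowups}(a) holds for every scale average. If the
convergence in Theorem~\ref{thm:product} failed, a sequence of intervals
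witnessing the failure would define an average that contradicts it.

Put $\theta(p)=C\inf_c\bigl(m\{\|P_\omega\|>2^c\}+c/p\bigr)$, with the
constant of Proposition~\ref{prop:slabs}. Then $\theta(p)\to0$ as
$p\to\infty$. Propositions~\ref{prop:key} and~\ref{prop:slabs} give
\[
 \limsup_{\eps\to0}\Bigl|S^\xi(I,p)-\sum_{i\in I}g_i(\eps)\Bigr|\le\theta(p)
\]
for all $I$ and $p$. The first term does not depend on $\eps$, and the second
does not depend on $p$. Hence each $g_i(\eps)$ has a limit
$\gamma_i(\xi)\in[0,d_i]$, and \eqref{eq:additive} holds. Letting $\eps\to0$
in Proposition~\ref{prop:key} gives $h(\xi)=\sum_i\lambda_i\gamma_i(\xi)$.
This proves Theorem~\ref{thm:formula}.

The number $F(e_i)$ is an average of conditional entropies given $\zeta$ and
a grid, so it cannot increase when $\xi$ is refined. This proves the
inequality in Theorem~\ref{thm:comparison}. The equality case is
Proposition~\ref{prop:blowups}(b).

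Finally, put $\psi(s)=-\int\log\mu^\xi_\omega(B(x,2^{-s}))\,dm$. For the full
index set $I$, the slab is the ball $B(x,2^{-s-p})$. Thus
\[
 S^\xi(I,p)\log2=\tfrac1p\Av_s(\psi(s+p)-\psi(s))=\Av_s(\psi(s+1)-\psi(s)).
\]
For a Ces\`aro average this equals $\lim_l\psi(T_l)/T_l$, which proves
\eqref{eq:total}.
\end{proof}

\subsection{Metric entropy and dimension}

We return to a single diffeomorphism.

\begin{lemma}\label{lem:leaves}
Let $\xi$ be admissible. Suppose that almost every atom lies in an
injectively immersed connected $C^1$ submanifold, whose tangent space at
almost every point is $\bigoplus_{i\notin I}E^i$. Then $\gamma_i(\xi)=0$ for
$i\in I$. If, in addition, the conditional measures have exact dimension
$\delta$ in these submanifolds, then $\sum_i\gamma_i(\xi)=\delta$ for every
Ces\`aro average.
\end{lemma}
\begin{proof}
Cover each submanifold by countably many small embedded open disks. Almost
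every $x$ is an $m^\xi_x$-density point of a disk containing it. For fixed
$p$ and small $r$, the part of this disk in $B(x,r)$ lies in $B^I(x,r,p)$.
The integrand in \eqref{eq:slab} therefore tends to zero almost everywhere,
and uniform integrability gives $S^\xi(I,p)=0$.

The same density property shows that intrinsic and ambient balls give the
same pointwise dimension. By Lemma~\ref{lem:doubling},
$\int m^\xi_x(B(x,r))^{-1}\,dm\le Cr^{-d}$ for $r\le1$. So the integrands in
\eqref{eq:total} are uniformly integrable, and their integrals tend to
$\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
The entropy is finite \cite{Ruelle}, so a finite generator exists
\cite{Krieger}. Its past satisfies $f\xi\prec\xi$ and
$H_m(f^{-1}\xi\mid\xi)=h_m(f)$. Theorem~\ref{thm:formula} gives the first
equality in \eqref{eq:metric}. The inequality follows from
$0\le\gamma_i(\xi)\le\gamma_i(m)$. The last equality is \eqref{eq:formula}
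for the trivial partition.

If $E^u\oplus E^{cs}$ is dominated, then
$H_m(f^{-1}\xi^u\mid\xi^u)=h_m(f)$ by \cite[Theorem~1.2]{Tong3}.
Lemma~\ref{lem:leaves} gives $\gamma_i(\xi^u)=0$ when $\lambda_i\le0$, and
\eqref{eq:unstable} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
Choose a Ces\`aro average along radii that realize $\delta$. By
\eqref{eq:total}, $\delta=\sum_i\gamma_i(m)$. Since
$\sum_i\lambda_i\gamma_i(m)=0$, we get $\delta\le\dim_Lm$. If $h_m(f)>0$,
then \eqref{eq:metric} gives $\lambda_1>0>\lambda_k$ and
\[
 \lambda_1\sum_{\lambda_i>0}\gamma_i(m)\ge h_m(f),\qquad
 |\lambda_k|\sum_{\lambda_i<0}\gamma_i(m)\ge h_m(f).\qedhere
\]
\end{proof}

\subsection{The classical settings}

Let $\lambda_1,\dots,\lambda_u$ be the positive exponents. Suppose that $f$
is $C^{1+\beta}$, or that the splitting into their $u$ Oseledets bundles and
$E^{cs}$ is dominated on $\supp m$. There are then nested unstable manifolds
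$W^j$, $1\le j\le u$, tangent to $E^1\oplus\dots\oplus E^j$. Let $\eta_j$ be
an increasing generating partition subordinate to $W^j$. By
\cite{LY2,Brown} and \cite[Theorem~1.3]{Tong3}, its conditional measures have
an exact dimension $\delta_j$. The numbers $\delta_j$ and
$h_j=H_m(f^{-1}\eta_j\mid\eta_j)$ do not depend on the choice of $\eta_j$,
and
\begin{equation}\label{eq:classical}
 h_j-h_{j-1}=\lambda_j(\delta_j-\delta_{j-1}),\qquad h_0=\delta_0=0 .
\end{equation}

\begin{proposition}\label{prop:classical}
In these settings, every Ces\`aro average gives
$\gamma_i(\eta_u)=\delta_i-\delta_{i-1}$ for $1\le i\le u$.
\end{proposition}
\begin{proof}
Replacing $\eta_j$ by $\eta_j\vee\dots\vee\eta_u$, we may assume that
$\eta_u\prec\dots\prec\eta_1$. Let $\eta_0$ be the partition into points.
Lemma~\ref{lem:leaves} and Theorem~\ref{thm:formula} give
$\gamma_i(\eta_j)=0$ for $i>j$, together with
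$\sum_i\gamma_i(\eta_j)=\delta_j$ and $\sum_i\lambda_i\gamma_i(\eta_j)=h_j$.
Thus \eqref{eq:classical} reads
\[
 \sum_{i<j}(\lambda_i-\lambda_j)
 \bigl(\gamma_i(\eta_j)-\gamma_i(\eta_{j-1})\bigr)=0 .
\]
Each term is nonnegative by Theorem~\ref{thm:comparison}, so each vanishes.
It follows that $\gamma_i(\eta_u)=\gamma_i(\eta_i)=\delta_i-\delta_{i-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyperbolic}]
The conditional measures of $\xi^u$ and $\xi^s$ have exact dimensions $d^u$
and $d^s$, and $m$ has exact dimension $d^u+d^s$; see \cite{BPS} and
\cite[Theorem~1.6]{Tong3}. Fix a Ces\`aro average. Lemma~\ref{lem:leaves},
applied to $\xi^u$, to $\xi^s$, and to the trivial partition, gives
\[
 \sum_{\lambda_i>0}\gamma_i(\xi^u)+\sum_{\lambda_i<0}\gamma_i(\xi^s)
 =d^u+d^s=\sum_i\gamma_i(m).
\]
By Theorem~\ref{thm:comparison}, equality holds term by term. The same
theorem shows that the $i$-th marginal of $m_{x,r}$ is at average distance
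zero from that of $m^u_{x,r}$ if $\lambda_i>0$, and from that of $m^s_{x,r}$
if $\lambda_i<0$. By Theorem~\ref{thm:product}, each of these three measures
is at average distance zero from the product of its marginals. Hence
$m_{x,r}$ is at average distance zero from $m^u_{x,r}\otimes m^s_{x,r}$. This
holds for every Ces\`aro average, which gives the stated limit.
\end{proof}

\subsection{The Furstenberg entropy formula}

\begin{proof}[Proof of Corollary~\ref{cor:furstenberg}]
Let $\Omega=\Diff^1(M)^\Z\times M$ and $T((g_n),x)=((g_{n+1}),g_0x)$. Let $m$
be the natural extension of $\rho^{\mathbb N}\times\nu$, which is ergodic.
With $\pi\omega=x$ and $f_\omega=g_0$, this is a $C^1$ cocycle. Let $\xi$ be
the partition determined by $(g_n)_{n\ge0}$. Then $\xi_1\prec\xi$ and
$\xi_{[N]}=\xi_{-N}$, and
\[
 \mu^\xi_\omega=\nu,\qquad \mu^{\xi_{-1}}_\omega=(g_{-1})_*\nu .
\]

We check that $\xi$ is admissible. By invariance and \eqref{eq:information},
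\[
 \Inf(X_0;\xi_{-N}\mid\xi)
 =\lim_{n\to\infty}\bigl(H_m([2^nX_0]\mid\xi)-H_m([2^nX_N]\mid\xi)\bigr).
\]
Refining $\xi$ by $\pi^{-1}\U$ and $(\pi T^N)^{-1}\U$ changes each entropy by
at most $C$. On an atom of the refined partition, $X_0$ is a Lipschitz
function of $X_N$, with constant $C\exp\sum_{0\le t<N}\ell\circ T^t$.
Lemma~\ref{lem:grids}(b) bounds the limit by $dN\int\ell\,dm+C$, which is
finite.

Thus $\xi$ is admissible, and
$h(\xi)=-\Inf(X_0;\xi_{-1}\mid\xi)=-h_F(\nu)$. Theorem~\ref{thm:cocycle}
gives the product structure and the formula, with
$\gamma_i(\nu)=\gamma_i(\xi)$. The inequality follows from
$0\le\gamma_i(\nu)\le d_i$.
\end{proof}

\end{document}
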